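\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tX}{\widetilde X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\numberwithin{equation}{section}

\begin{document}
\title{Stable wave breaking and generic blow-up for the Euler-Poincar\'e equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that finite time blow-up is generic for the Euler-Poincar\'e equations in $\R^N$. For $\alpha>0$, $N\ge2$ and all sufficiently large $s$, we construct an open set of data in $H^s(\R^N)$ whose solutions break: the velocity stays bounded, while its gradient blows up at the exact rate $2/(T-t)$. No symmetry is assumed. Every datum with a global solution lies on the boundary of this set, so blow-up occurs on an open and dense subset of $H^s(\R^N)$. For the zero dispersion equation ($\alpha=0$) we prove generic blow-up for every $s>N/2+1$, and we show that every nonzero Schwartz datum blows up.
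\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the Euler-Poincar\'e equations in $\R^N$,
$$
(EP)\quad\left\{\begin{aligned}
&\partial_t m+(u\cdot\nabla)m+(\nabla u)^\top m+(\dv u)\,m=0,\\
&m=(1-\alpha\Delta)u,\\
&u(0,x)=u_0(x).
\end{aligned}\right.
$$
The unknowns are the velocity $u$ and the momentum $m$, and $\alpha\ge0$ is the dispersion parameter. The system goes back to Holm, Marsden and Ratiu \cite{HMR}. It describes geodesics on the diffeomorphism group, and in that role it is used in template matching \cite{You}.

For $N=1$ and $\alpha>0$, (EP) is the Camassa-Holm equation \cite{CH}, whose singularities are well understood. Constantin and Escher proved wave breaking and found its rate \cite{CE1,CE2}. McKean characterized the breaking data by the sign pattern of the momentum \cite{McK}. The local structure of the singularity is studied in \cite{KKY}.

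In higher dimensions, Chae and Liu \cite{CL} proved local existence and a blow-up criterion. For $\alpha=0$ they also obtained blow-up when $u_0$ is odd and $\dv u_0(0)<0$. For $\alpha>0$, Li, Yu and Zhai \cite{LYZ} found both blowing up and global solutions with radial gradient momentum. Radial blow-up for other inertia operators is treated in \cite{BPV1,BPV2,BHPV}, and data which reduce the system to one space variable are treated in \cite{LY,LYZhu}. Most recently Luo, Yin and Zheng \cite{LYZheng} proved blow-up for rotationally equivariant flows in $\R^2$ with tangential momentum. All these results for $N\ge2$ rest on an exact symmetry, and so they concern nowhere dense sets of data. To our knowledge, no open set of blowing up data was known for $\alpha>0$ and $N\ge2$.

We remove the symmetry and prove that the blowing up data contain a set which is both open and dense. The main difficulty for $\alpha>0$ is that the Riccati equation for $\nabla u$ contains singular integrals of the same size as its quadratic term. We show that they are local to leading order when the compression takes place in a thin layer, and that this geometry persists up to the singular time.

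Several of our tools are borrowed. Following the infimum of the slope is the method of \cite{CE1}. Regularity along a transported foliation is familiar from vortex patches \cite{Che} and shock formation \cite{Ali,Chr}. The damping of high derivatives by a time dependent rescaling is used, for instance, in \cite{BSV}. For $\alpha=0$ we use a virial argument in the spirit of Sideris \cite{Sid}, based on the identity behind the Liouville theorem of \cite{CL}.

The sections are arranged as follows. Section 2 recalls the local theory and rewrites (EP) in a frame attached to a transported foliation.

Section 3 contains the main result, Theorem \ref{main}. For $\alpha>0$, $N\ge2$ and $s\ge s_0(N)$, every datum in $H^s$ with a global solution is a limit of data which break in a stable way. In particular, the data with global solutions are nowhere dense. The a priori estimate on which this rests is proved in Section 4.

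Section 5 deals with $\alpha=0$. There generic blow-up holds for all $s>N/2+1$, and both hypotheses of the blow-up theorem of \cite{CL} can be dropped for data with mild decay. A standard approximation lemma is proved in the Appendix.

\section{Preliminaries and local existence}

We use the following known result. See \cite{CL,YY} for $\alpha>0$ and \cite{Kato,Maj} for $\alpha=0$.

\begin{thm}\label{lwp}
Let $\alpha\ge0$, $s>N/2+1$ and $u_0\in H^s(\R^N)$. Then (EP) has a unique maximal solution $u\in C([0,T);H^s)$, and $\int(|u|^2+\alpha|\nabla u|^2)\,dx$ is conserved. For some $c=c(N,s,\alpha)>0$ one has $T>c/\|u_0\|_{H^s}$, and $\|u(t)\|_{H^s}\le2\|u_0\|_{H^s}$ up to that time. If $T<\infty$, then $\int_0^T\|\nabla u\|_{L^\infty}dt=\infty$.
\end{thm}

In particular the lifespan $T$ does not depend on $s$. If $u$ is a solution, so is $\kappa u(\kappa t,x)$ for any real $\kappa$. The substitution $u=\sqrt\alpha\,\tilde u(t,x/\sqrt\alpha)$ reduces $\alpha>0$ to $\alpha=1$. Until Section 5 we take $\alpha=1$ and $N\ge2$.

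Set $D_t=\partial_t+u\cdot\nabla$ and $A=\nabla u$, that is, $A_{il}=\partial_lu_i$. With summation over repeated indices,
$$
(1-\Delta)D_tu_i=D_tm_i-\Delta u_j\,\partial_ju_i-2\partial_lu_j\,\partial_j\partial_lu_i .
$$
Inserting (EP) and collecting divergences gives
\begin{equation}\label{P}
D_tu=P,\qquad (1-\Delta)P=\dv Q+q,\qquad D_tA=\nabla P-A^2,
\end{equation}
where the divergence is taken row by row and
$$
Q=A^\top A-AA^\top-A^2+(\tr A)A-\tfrac12|A|^2\,\mathrm{Id},\qquad q=-A^\top u-(\tr A)u .
$$

A {\it label} is a function $g=cx_1+c'+\tilde g$ with $c>0$, $\tilde g\in H^s$ and $\inf\partial_1g>0$. Here $s$ is large. Then $\xi=(g,x_2,\dots,x_N)$ is a global coordinate system. From now on $j$ and $l$, when used as coordinate indices, run over $2,\dots,N$, and $\mu$ runs over $1,\dots,N$. Put
$$
\rho=\frac1{\partial_1g},\quad h_j=-\rho\,\partial_jg,\quad \nu=\rho\nabla g=(1,-h),\quad n=\frac\nu{|\nu|},\quad\tau_j=e_j+h_je_1 .
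$$
The coordinate vector fields $X_\mu=\partial/\partial\xi_\mu$ are $X_1=\rho\partial_1$ and $X_j=\tau_j\cdot\nabla$. They commute, and
\begin{equation}\label{frame}
dx=\rho\,d\xi,\qquad \nabla f=(\partial_1f)\nu+\sum_j(X_jf)e_j,\qquad\partial_1h_j=X_j\log\rho .
\end{equation}
We decompose $A$ in this frame:
$$
b=\partial_1u,\quad \beta=\nu\cdot b,\quad\gamma_j=\tau_j\cdot b,\quad Y_j=X_ju,\quad B=(\gamma,Y),\quad V=(\beta,B).
$$
The map $A\mapsto V$ is a linear isomorphism depending smoothly on $h$. For bounded $h$,
\begin{equation}\label{A}
A=b\otimes\nu+\sum_jY_j\otimes e_j=\beta\,n\otimes n+O(|B|).
\end{equation}

We always transport the label by the flow, $D_tg=0$. Then $\tilde g\in C([0,T);H^s)$. As long as $\inf\partial_1g>0$, in the coordinates $\xi$ we have
\begin{equation}\label{comm}
D_t=\partial_t|_\xi+\sum_lu_lX_l,\qquad\text{so that}\qquad[X_\mu,D_t]=\sum_l(X_\mu u_l)X_l .
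\end{equation}
The nonlocal part of $\nabla P$ will be measured by
$$
E=\nabla P+(Qn)\otimes n .
$$

\begin{lem}\label{ode}
If $|h|\le2$, then
$$
D_t\log\rho=\beta,\qquad D_th_j=\nu\cdot Y_j,\qquad D_t\beta=-\tfrac12\beta^2+\cR,
$$
and, with a constant $C_0$ depending only on $N$,
$$
|\cR|\le C_0(|E|+|Y||A|+|\gamma|^2),\quad |D_t\gamma|\le C_0(|E|+|Y||A|),\quad|D_tY|\le C_0(|E|+|Y|^2).
$$
\end{lem}

\noindent{\it Proof.} The first two identities follow from $D_t\nabla g=-A^\top\nabla g$. For the matrix $b\otimes\nu$ the terms $-A^2$ and $(\tr A)A$ in $Q$ cancel. Hence, by \eqref{A},
$$
Q\nu=|\nu|^2\big(\tfrac12|b|^2\nu-\beta b\big)+O(|Y||A|),\qquad Ab=\beta b+O(|Y||A|).
$$
By \eqref{P},
$$
D_tb=Ee_1-|\nu|^{-2}Q\nu-Ab=-\tfrac12|b|^2\nu+O(|E|+|Y||A|).
$$
Take the scalar product with $\nu$ and with $\tau_j$. Since $|D_th|=O(|Y|)$ and $|b|^2|\nu|^2=\beta^2+O(|\gamma|^2)$, this gives the claims for $\beta$ and $\gamma$. Finally, \eqref{comm} gives $D_tY_j=X_jP-\sum_l(X_ju_l)Y_l$, and $X_jP=E\tau_j$ because $n\cdot\tau_j=0$. $\square$

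\section{Generic finite time blow up}

\begin{defin}
A solution with lifespan $T$ {\em breaks} if $T<\infty$, $\sup_{t<T}\|u(t)\|_{L^\infty}<\infty$, and as $t\to T$,
$$
(T-t)\|\nabla u\|_{L^\infty}\to2,\qquad (T-t)\inf_x\dv u\to-2,
$$
$$
\sup_x\dv u+\|\nabla u-(\nabla u)^\top\|_{L^\infty}=O\big((T-t)^{-3/5}\big).
$$
We denote by $\cW$ the interior in $H^s$ of the set of data whose solutions break, and by $\cG$ the set of data in $H^s$ with $T=\infty$.
\end{defin}

\begin{thm}\label{main}
Let $N\ge2$. There is $s_0=s_0(N)$ such that for $\alpha>0$ and $s\ge s_0$ there exists $w_0\in C_0^\infty(\R^N)$ with the following property. For every $v_0\in\cG$ and every $\kappa>0$,
$$
v_0+\kappa\,w_0(\cdot-z)\in\cW\qquad\text{for all sufficiently large }|z| .
$$
Consequently $\cG\subset\partial\cW$, and the data whose solutions blow up in finite time contain an open and dense subset of $H^s(\R^N)$.
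\end{thm}

\noindent{\it Remark 3.1.} By time reversal, generic data blow up in both time directions. No global solution in $H^s$, including those of \cite{LYZ}, has a neighborhood of global solutions.

\medskip
\noindent{\it Remark 3.2.} Since the lifespan does not depend on $s$, the blowing up data are dense in $H^s$ for every $s>N/2+1$. We do not know whether they contain an open set when $N/2+1<s<s_0$; our $s_0$ is large and we have not computed it. Nor do we claim that every singularity is of the above type.

\medskip
The proof uses a functional which measures how close $u$ is to a compression in a thin layer. Fix
$$
\e=\frac1{100N},\qquad p=\frac{3N+3}\e .
$$
An integer $k\ge1/\e$, depending only on $N$, will be chosen in Section 4, and $s_0=k+N/2+4$. For $s\ge s_0$ all the derivatives used below exist classically. We write $\|\cdot\|$ for the norm of $L^p(dx)$, $\|\cdot\|_\infty$ for that of $L^\infty$, and $\|X^if\|=\max_{|\sigma|=i}\|X^\sigma f\|$. It is essential that {\it constants denoted by $C_0$ depend only on $N$, and not on $k$}. Constants denoted by $C$, or implicit in $\lesssim$, may depend on $k$.

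For $u\in H^s$ and a label $g$ with $\inf\beta<0$, set
$$
M=-\inf\beta,\qquad r=M^{1/2+8\e},\qquad\lambda=M^{1+10\e},\qquad\tX=\lambda^{-1}X,
$$
$$
U=(V/M,\ \log\rho,\ h),\qquad W=\max\big\{r,\ M^\e\rho^{-1/2}\mathbf 1_{\{|g|\le1\}}\big\}.
$$
Let $\Theta=\Theta(u,g)$ be the largest of the following quantities:
\begin{align*}
&\text{(a)}\quad\|\rho\|_\infty,\qquad\|h\|_\infty,\qquad M^{-3}\|1/\rho\|_\infty,\qquad M^{-\e}\|u\|_{H^1};\\
&\text{(b)}\quad M^\e r^{-1}\|Y\|_\infty,\qquad r^{-1}\|\gamma\|_\infty,\qquad r^{-1}\sup\beta,\qquad\sup(-\beta/W);\\
&\text{(c)}\quad M^{-2-\e}\|X\beta\|,\qquad M^{-1-2\e}\|X(\log\rho,h)\|;\\
&\text{(d)}\quad M^{8\e}\|\tX^kU\| .
\end{align*}
Throughout, $M$ is assumed to be large in terms of $N$ and $k$.

\begin{prop}\label{key}
There is $M_*=M_*(N)$ with the following property. If $M(u_0,g_0)\ge M_*$ and $\Theta(u_0,g_0)\le1$, then the solution with datum $u_0$ breaks. Moreover the transported function $g(t)$ remains a label, $M(t)\to\infty$ as $t\to T$, and $\Theta(t)\le\Theta(0)+1/4$ for all $t<T$.
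\end{prop}

We postpone the proof to Section 4, and first record what a bound on $\Theta$ implies. If $\Theta\le2$, then $M^{-3}/2\le\rho\le2$. Apply the Sobolev inequality on $\xi$-cubes of side $M^{-3}$, and the usual interpolation inequality in $L^p(d\xi)$. Passing between $dx$ and $d\xi$ costs a factor $CM^{3/p}$, so our choice of $p$ gives
\begin{align}
\|f\|_\infty&\lesssim M^\e\big(\|f\|+M^{-3}\|Xf\|\big),\label{sob}\\
\|X^if\|&\lesssim M^\e\|f\|^{1-i/i'}\|X^{i'}f\|^{i/i'},\qquad0<i<i'\le k .\label{int}
\end{align}

\begin{lem}\label{static}
Let $\Theta\le2$ and $\Sigma=\{|\beta|>2r\}$. Then $|\beta|\le M$, and
\begin{gather}
\|V\|_\infty\le C_0M,\quad\|V\|\lesssim M,\quad\|B\|_\infty+\|B\|\lesssim r,\quad\|XV\|\lesssim M^{2+\e},\label{low}\\
\|\tX^iU\|\lesssim M^{-7\e}\ \ (1\le i\le k),\qquad\|\tX^iU\|_\infty\lesssim M^{-6\e}\ \ (1\le i<k),\label{mid}\\
\int_\R\beta^2\,\mathbf 1_\Sigma\,dx_1\le8M^{2\e}\quad\text{for all }x'=(x_2,\dots,x_N),\label{thin}\\
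\|Xu\|_\infty\lesssim r,\qquad\|u\|_\infty\lesssim M^{1/2}.\label{uinf}
\end{gather}
Also $|A|\lesssim|\beta|$ on $\Sigma$ and $|A|\lesssim r$ off $\Sigma$.
\end{lem}

\noindent{\it Proof.} The pointwise bounds on $\beta,V,B,A$ follow from (b) and \eqref{A}. The $L^p$ bounds on $V$ and $B$ follow by interpolation with $\|V\|_{L^2}\lesssim M^\e$. By \eqref{int}, (d) and $k\ge1/\e$,
$$
\|XB\|\lesssim M^\e r^{1-1/k}(M\lambda^k)^{1/k}\le M^{2\e}r\lambda\le M^2 .
$$
With (c), this completes \eqref{low} and gives $\|\tX U\|\lesssim M^{-8\e}$. Applying \eqref{int} to $XU$, and then \eqref{sob}, we get \eqref{mid}.

On $\Sigma$ we have $2r<-\beta\le2W$. Hence $|g|\le1$ and $\rho\beta^2\le4M^{2\e}$ there. Since $dx_1=\rho\,dg$ on each line $x'=\text{const}$, \eqref{thin} follows. So does the bound on $X_1u=\rho b$, while $X_ju=Y_j$.

Finally, let $|x-y|\le d$. Join $x$ to $y$ by moving first in a level set of $g$, which is a graph of slope at most $2$, and then in the $x_1$ direction. By \eqref{thin}, $|u(x)-u(y)|\lesssim rd+M^{2\e}/r$. Averaging in $y$ gives $|u(x)|\lesssim rd+1+d^{-N/2}M^\e$. Take $d=M^{-8\e}$. $\square$

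\medskip
Call a function {\it negligible} if its $L^p$ norm is $\lesssim M^{-12\e}$. By \eqref{mid}, a product of two or more factors $\tX^{\sigma_i}U$, with $|\sigma_i|\ge1$ and $\sum|\sigma_i|\le k$, is negligible. Since $Xu=(\rho b,Y)$, the derivatives $\tX^\sigma(u/M)$ with $1\le|\sigma|\le k$ are $O(1/\lambda)$ in $L^p\cap L^\infty$. Thus, if $F$ is a fixed smooth function of the bounded variables $(V/M,\rho,h,u/M)$, the chain rule gives
\begin{equation}\label{chain}
\|\tX^\sigma F\|\le C_0\|\tX^\sigma U\|+CM^{-12\e},\qquad1\le|\sigma|\le k,
\end{equation}
where $C_0$ depends on $F$ but not on $k$. Likewise $\|\tX^\sigma F\|_\infty\lesssim M^{-6\e}$ for $1\le|\sigma|<k$.

The next lemma says that a layer which is steep enough is insensitive to a smooth background of any given size.

\begin{lem}\label{pert}
For every $\Lambda>0$ there is $M_\Lambda$ with the following property. If $\Theta(w,g)\le1/2$, $M(w,g)\ge M_\Lambda$, and $f\in H^s$ satisfies $\|f\|_{H^{s-1}}\le\Lambda$, then $\Theta(w+f,g)\le1$ and $M(w+f,g)\ge M_*$.
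\end{lem}

\noindent{\it Proof.} For fixed $g$, the quantity $V$ is linear in $u$. The Cartesian derivatives of $f$ of order at most $k+1$ are $O(\Lambda)$ in $L^p\cap L^\infty$. The coefficients of the fields $X_\mu$ are $1,\rho,h_j$. So \eqref{mid}, applied to $(w,g)$, gives
$$
\|V(f)\|_\infty\lesssim\Lambda,\qquad\|\tX^iV(f)\|\lesssim\Lambda\quad(1\le i\le k).
$$
Hence adding $f$ changes $M$ by $O(\Lambda)$, and changes all the weights in (a)--(d) by factors $1+O(\Lambda/M)$. The direct contribution of $f$ to each quantity is $O(\Lambda M^{-\e})$. $\square$

\medskip
We also need the fact that distant solutions interact weakly. Write $w^z(t,x)=w(t,x-z)$.

\begin{lem}\label{far}
Let $v,w\in C([0,t_1];H^s)$ be solutions. There is $\delta>0$ such that, for all large $|z|$, every solution $u$ with $\|u(0)-v(0)-w^z(0)\|_{H^s}<\delta$ exists on $[0,t_1]$ and satisfies $\|u-v-w^z\|_{H^{s-1}}\le1$ there.
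\end{lem}

The proof is in the Appendix.

\medskip
\noindent{\it Proof of Theorem \ref{main}.}

{\it Step 1.} Choose $\zeta\in C_0^\infty(\R^N)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. Choose $\Psi\in C^\infty(\R)$ with $0\le\Psi'\le1=\Psi'(0)$ and $\operatorname{supp}\Psi'\subset[-1,1]$. For large $L$ set
$$
w_0=-L^{-1}\zeta(x)\Psi(L^2x_1)\,e_1,\qquad g_0=L^2x_1 .
$$
Then $\rho=L^{-2}$, $h=0$, $\gamma=0$, $Y=O(L^{-1})$, and
$$
\beta=-L\zeta\,\Psi'(g_0)+O(L^{-1}),\qquad M=L+O(L^{-1}).
$$
Moreover $\|w_0\|_{H^1}=O(1)$, and $\|X^iV\|\lesssim L$ for $i\le k$. Therefore $\Theta(w_0,g_0)=O(L^{-\e})$.

Fix $L$ so that $\Theta\le1/4$ and $M\ge M_*$. By Proposition \ref{key}, the solution $w$ has a finite lifespan $T_w$. It satisfies $\Theta(w(t),g(t))\le1/2$ for all $t<T_w$, and $M(w(t),g(t))\to\infty$ as $t\to T_w$.

{\it Step 2.} Let $v_0\in\cG$, with solution $v$, and put
$$
\Lambda=1+\max_{0\le t\le T_w}\|v(t)\|_{H^{s-1}} .
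$$
Choose $t_1<T_w$ with $M(w(t_1),g(t_1))\ge M_\Lambda$. Let $|z|$ be large, and let $u_0$ be within $\delta$ of $v_0+w_0^z$ in $H^s$. By Lemma \ref{far},
$$
u(t_1)=w^z(t_1)+f,\qquad\|f\|_{H^{s-1}}\le\Lambda .
$$
Both $M$ and $\Theta$ are unchanged when the field and the label are translated together. By Lemma \ref{pert}, the pair $(u(t_1),g^z(t_1))$ satisfies the hypotheses of Proposition \ref{key}, so $u$ breaks. Thus $v_0+w_0^z\in\cW$.

{\it Step 3.} The sets $\cG$ and $\cW$ are invariant under multiplication by positive constants. Step 2 applied to $v_0/\kappa$ gives $v_0+\kappa w_0^z\in\cW$ for large $|z|$. Letting $\kappa\to0$, we get $\cG\subset\overline\cW\setminus\cW=\partial\cW$. The boundary of an open set is closed and nowhere dense. Its complement is the required open dense set. $\square$

\section{Estimates up to the blow-up time}

In this section we prove Proposition \ref{key}. Consider the largest time interval, starting at $0$, on which $g$ is a label, $\Theta\le2$ and $M\ge M(0)/2$. The functions $M$ and $\Theta$ are continuous in time; for the last quantity in (b) this is seen by following trajectories, on which $g$ is constant. Steps 1--5 take place on this interval. We shall use the Calder\'on-Zygmund estimate \cite{Ste}
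\begin{equation}\label{cz}
(1-\Delta)\phi=\dv F+f\quad\Longrightarrow\quad\|\phi\|+\|\nabla\phi\|\le C_0(\|F\|+\|f\|).
\end{equation}

{\it Step 1. Lower order derivatives of $P$.} Put $Z=M^{-2}(P,\nabla P)$ and $Z_0=M^{-2}(Q,q)$. By Lemma \ref{static} and \eqref{cz}, $\|Z_0\|+\|Z\|\lesssim1$. Also $\|Z_0\|_\infty\le C_0$, and \eqref{chain} applies to $Z_0$.

Let $\Gamma_\mu$ be the Jacobian matrix of $X_\mu$, so $\Gamma_1=e_1\otimes\nabla\rho$ and $\Gamma_j=e_1\otimes\nabla h_j$. By \eqref{frame}, its entries are linear combinations of $X(\log\rho,h)$ with coefficients polynomial in $\rho$ and $h$. For each of these fields,
$$
\nabla Xf=(X+\Gamma^\top)\nabla f,\qquad(X+\tr\Gamma)\dv F=\dv\big((X+\tr\Gamma-\Gamma)F\big).
$$
We use the power $\sigma$ to denote an ordered product of such operators. Apply $(X+\tr\Gamma)^\sigma$ to each row of the equation $P-q=\dv(\nabla P+Q)$. This gives $(1-\Delta)X^\sigma P=\dv F_\sigma+f_\sigma$, where
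\begin{align*}
F_\sigma&=(X+\tr\Gamma-\Gamma)^\sigma(\nabla P+Q)-(X+\Gamma^\top)^\sigma\nabla P,\\
f_\sigma&=(X+\tr\Gamma)^\sigma(q-P)+X^\sigma P .
\end{align*}
The terms $X^\sigma\nabla P$ and $X^\sigma P$ cancel in these expressions. Moreover $X^\sigma\nabla P-\nabla X^\sigma P=[X^\sigma-(X+\Gamma^\top)^\sigma]\nabla P$. Hence \eqref{cz} bounds $\|\tX^\sigma Z\|$ by $C_0\|\tX^\sigma Z_0\|$ plus $C_0$ times the norms of terms of the form
\begin{equation}\label{terms}
\Big(\prod_{i=1}^{a}\tX^{\sigma_i}(\Gamma/\lambda)\Big)\tX^{\sigma_0}(Z,Z_0),\qquad a\ge1,\quad|\sigma_0|+\sum_{i=1}^a(|\sigma_i|+1)=|\sigma| .
\end{equation}
If $|\sigma|<k$, each factor containing $\Gamma$ is $O(M^{-6\e})$ in $L^\infty$, by \eqref{mid}. Induction on $|\sigma|$ yields
\begin{equation}\label{Zmid}
\|\tX^iZ\|\lesssim M^{-6\e},\qquad1\le i<k .
\end{equation}

{\it Step 2. The singular integrals are local to leading order.} We claim that
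\begin{equation}\label{E}
\|E\|\lesssim rM^{1-3\e},\qquad\|E\|_\infty\lesssim rM^{1-2\e}.
\end{equation}
Since $\|XE\|\lesssim\lambda M^2$ by \eqref{chain} and \eqref{Zmid}, the second bound follows from the first and \eqref{sob}.

Let $\chi=\chi_0(\beta/r)$, where $\chi_0$ is smooth, vanishes on $[-2,2]$, and equals $1$ outside $[-3,3]$. The matrix $(1-\chi)Q$ is $O(r^2)$ in $L^\infty$ and $O(M^{2\e})$ in $L^1$, so $\|(1-\chi)Q\|\lesssim r^2$. Also $\|q\|\lesssim M^{3/2}$ by \eqref{uinf}. Both bounds are below $rM^{1-3\e}=M^{3/2+5\e}$. By \eqref{cz}, it therefore suffices to prove that, for each row $F$ of $\chi Q$,
\begin{equation}\label{row}
\|\nabla\phi+(F\cdot n)n\|\lesssim rM^{1-3\e},\qquad\text{where }\phi=(1-\Delta)^{-1}\dv F .
\end{equation}

Put $G=\lambda|V|+|XV|$ and $J=|\beta|\,G\,\mathbf 1_\Sigma$. Then $\|G\|\lesssim\lambda M$. We have $|X(\log\rho,h)|\lesssim\lambda$ everywhere, $|A|\lesssim|\beta|$ on $\Sigma$, and $|\beta|\le3r$ where $X\chi\ne0$. Therefore
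\begin{equation}\label{FJ}
\lambda|F|+|XF|\lesssim J .
\end{equation}
Let $I=(1+\partial_1)^{-1}$, which is convolution in $x_1$ with $e^{-x_1}\mathbf 1_{\{x_1>0\}}$. Let $p'$ be the exponent conjugate to $p$. On each line $x'=\text{const}$, the inequalities of Young and H\"older, together with \eqref{thin}, give
$$
\|IJ\|_{L^p(dx_1)}\le\|\beta\mathbf 1_\Sigma\|_{L^{p'}(dx_1)}\|G\|_{L^p(dx_1)}\lesssim r^{-1+2/p}M^{2\e}\|G\|_{L^p(dx_1)} .
$$
Integrating in $x'$, we find
\begin{equation}\label{IJ}
\|IJ\|\lesssim r^{-1}M^{3\e}\lambda M=rM^{1-3\e}.
\end{equation}

Now split $F$ into normal and tangential parts:
$$
F=f\nu+\sum_jc_j\tau_j,\qquad f=\frac{F\cdot\nu}{|\nu|^2},\quad c_j=F_j+fh_j .
$$
The functions $f$ and $c_j$ also satisfy \eqref{FJ}. Let $\psi=If$, so that $|\psi|\lesssim\lambda^{-1}IJ$. By \eqref{frame},
$$
\nabla\psi=f\nu+S,\qquad S=-\psi\nu+\sum_j(X_j\psi)e_j,
$$
$$
(1+\partial_1)X_j\psi=X_jf+(X_j\log\rho)(f-\psi).
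$$
The right side of the last equation is $O(J+IJ)$. Since $I$ is positive and bounded on $L^p$, we get $\|S\|\lesssim\|IJ\|$. For the tangential part,
$$
\omega:=\dv\sum_jc_j\tau_j=\sum_j(X_jc_j+c_jX_j\log\rho)=O(J).
$$
Writing $\omega=(1+\partial_1)I\omega$, we arrive at
$$
(1-\Delta)(\phi+\psi)=\partial_1I\omega-\dv S+I\omega+\psi .
$$
By \eqref{cz}, $\|\nabla(\phi+\psi)\|\lesssim\|IJ\|$. As $\nabla\phi+(F\cdot n)n=\nabla(\phi+\psi)-S$, the bound \eqref{IJ} proves \eqref{row}.

\medskip
{\it Step 3. The top order derivatives of $P$.} By \eqref{E}, $\|\nabla P\|_\infty\le C_0M^2$ for large $M$. The kernel of $(1-\Delta)^{-1}$ and its gradient are integrable, so $\|P\|_\infty\le C_0M^2$ as well. Thus $\|Z\|_\infty\le C_0$.

Let $\Omega=\|\tX^kU\|$, and return to \eqref{terms} with $|\sigma|=k$. The expansion of each ordered product in Step 1 contains exactly one term with $a=1$ and $\sigma_0=0$. It is the one in which all the derivatives fall on the innermost $\Gamma$. Its norm is at most $C_0\Omega+CM^{-12\e}$. Every other term contains at least two differentiated factors, each of order less than $k$, and at most one of them is a derivative of $Z$. Such terms are negligible by \eqref{mid} and \eqref{Zmid}. With \eqref{chain} for $Z_0$, we conclude that
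\begin{equation}\label{Ztop}
\|\tX^kZ\|\le C_0\Omega+CM^{-12\e}.
\end{equation}

{\it Step 4. The pointwise quantities.} Lemma \ref{ode}, (b) and \eqref{E} give
\begin{equation}\label{R}
\|\cR\|_\infty+\|D_t\gamma\|_\infty\lesssim rM^{1-\e},\qquad\|D_tY\|_\infty\lesssim rM^{1-2\e},\qquad\|\cR\|\lesssim rM .
\end{equation}
The function $M(t)$ is locally Lipschitz. The infimum of $\beta$ is attained, because $\beta\to0$ at infinity. Differentiating along a minimizing trajectory, as in \cite{CE1}, we obtain for almost every $t$
\begin{equation}\label{M}
M'/M=\tfrac12M+O(r).
\end{equation}
In particular $M$ increases, and
\begin{equation}\label{time}
\int_0^tM^{1-\e}\,dt'\lesssim M(0)^{-\e}.
\end{equation}
We shall show that each quantity $\theta$ in (a)--(d) satisfies
\begin{equation}\label{goal}
\theta'\le CM^{1-\e}\qquad\text{for almost every }t .
\end{equation}
For the suprema it is enough to check this along each trajectory.

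For (a), we have $D_t\rho=\rho\beta\le4r$ and $|D_th|\lesssim r$. Next,
$$
D_t\log(M^{-3}/\rho)=-3M'/M-\beta\le0,
$$
and $\|u\|_{H^1}$ is conserved. For the first three quantities in (b), the weights decrease in time, so \eqref{goal} follows from \eqref{R} and $D_t\beta\le\cR$.

For the last quantity in (b) we need only consider points where $\beta<0$. Put $f_1=-\beta/r$ and $f_2=-\beta\rho^{1/2}M^{-\e}$. On a trajectory with $|g|>1$ we have $-\beta/W=f_1$, and otherwise $-\beta/W=\min\{f_1,f_2\}$. Where $-\beta/W=f_1$, we have $|\beta|\le2r$. Since $r'/r\ge M/5$,
$$
D_tf_1=\Big(\frac{|\beta|}2-\frac{r'}r\Big)f_1-\frac\cR r\le\frac{|\cR|}r .
$$
Where $-\beta/W=f_2$, we have $\rho^{1/2}M^{-\e}\le1/r$. Lemma \ref{ode} gives the exact identity $D_t(\rho^{1/2}\beta)=\rho^{1/2}\cR$, so again $D_tf_2\le|\cR|/r$. By \eqref{R}, \eqref{goal} holds in both cases.

\medskip
{\it Step 5. The derivatives.} By \eqref{A} and (b), $\dv u\le Cr$. Hence, for any $f$,
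$$
\frac d{dt}\|f\|\le\|D_tf\|+Cr\|f\| .
$$
By \eqref{P}, Lemma \ref{ode} and the definition of $V$,
\begin{equation}\label{U}
D_tU=M\big(F+K(h)Z\big)-\frac{M'}M\,(V/M,0,0),
\end{equation}
where $F$ is a fixed smooth function of $(V/M,h)$ and $K$ is a fixed smooth matrix function. Likewise $M^{-2}\cR$ has the form $F+K(h)Z$. So $\|X^2\cR\|\lesssim\lambda^2M^2$ by \eqref{chain} and \eqref{Zmid}. Interpolating with \eqref{R},
$$
\|X\cR\|\lesssim M^\e(rM)^{1/2}\lambda M=M^{11/4+15\e}\le M^3 .
$$
By \eqref{comm} and \eqref{uinf}, $D_tX\beta=-\beta X\beta+X\cR+O(r|X\beta|)$. In view of \eqref{M} and $|\beta|\le M$, the quantity $\theta=M^{-2-\e}\|X\beta\|$ satisfies
$$
\theta'\le\big(-\tfrac\e2M+Cr\big)\theta+CM^{1-\e}\le CM^{1-\e}.
$$
Next, $D_t(\log\rho,h)=(\beta,\nu\cdot Y)$. Together with \eqref{comm} and \eqref{low}, this gives $\|D_tX(\log\rho,h)\|\lesssim M^{2+\e}$, which is \eqref{goal} for the second quantity in (c).

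It remains to treat (d). Let $|\sigma|=k$. By \eqref{U}, \eqref{chain}, \eqref{Zmid}, \eqref{Ztop} and $\|Z\|_\infty\le C_0$,
$$
\|\tX^\sigma D_tU\|\le C_0M\Omega+CM^{1-12\e}.
$$
By \eqref{comm}, $\lambda^{-k}[X^\sigma,D_t]U$ is a linear combination of the terms
$$
\tX^{\sigma'}(X_\mu u_l)\,\tX^{\sigma''}U,\qquad|\sigma'|+|\sigma''|=k,\quad|\sigma''|\ge1 .
$$
Those with $\sigma'=0$ have norm at most $Cr\Omega$, by \eqref{uinf}. The others are $M$ times negligible functions, because $M^{-1}Xu$ is a smooth function of $(V/M,\rho,h)$. Therefore
$$
\Omega'\le\Big(-k\frac{\lambda'}\lambda+C_0M+Cr\Big)\Omega+CM^{1-12\e}.
$$
By \eqref{M}, $\lambda'/\lambda\ge M/2$ for large $M$. So $\theta=M^{8\e}\Omega$ satisfies
$$
\theta'\le\big(-\tfrac k2+C_0+1\big)M\theta+CM^{1-4\e}.
$$
Since $C_0$ does not depend on $k$, we may now fix $k\ge\max\{1/\e,\,2C_0+2\}$. Then \eqref{goal} holds for (d), and all the constants depend only on $N$.

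\medskip
{\it Step 6. Conclusion.} By \eqref{time} and \eqref{goal},
$$
\Theta(t)\le\Theta(0)+CM(0)^{-\e}\le\Theta(0)+\tfrac14
$$
if $M_*$ is large. Moreover $M(t)\ge M(0)$ and $\partial_1g=1/\rho\ge1/2$. By continuity, our interval is the whole of $[0,T)$.

By \eqref{M}, $(1/M)'=-\frac12+O(r/M)\le-\frac14$, so $T\le4/M(0)$. Since $\|\nabla u\|_\infty\lesssim M$, Theorem \ref{lwp} forces $M\to\infty$ as $t\to T$. Integrating the same equation from $t$ to $T$ gives $(T-t)M\to2$. We have $\nabla u=\beta\,n\otimes n+O(r)$ with $-M\le\beta\le2r$, and $r\le M^{3/5}$. This proves all the assertions of Definition 1 about $\nabla u$.

To bound $u$, we use
$$
|P|\lesssim\mathcal K*(|A|^2+|u|^2),\qquad\mathcal K(x)=|x|^{1-N}e^{-|x|/2}.
$$
The function $f=|u|^2+|A|^2\mathbf 1_{\R^N\setminus\Sigma}$ is $O(r^2)$ in $L^\infty$ and $O(M^{2\e})$ in $L^1$. Splitting the convolution at distance $r^{-2/N}$ gives
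$$
\mathcal K*f\lesssim r^{2-2/N}M^{2\e}\le M^{1-1/N+18\e}\le M^{1-\e}.
$$
For the remaining part, split at distance $M^{-2}$ and use \eqref{thin}:
$$
\mathcal K*(\beta^2\mathbf 1_\Sigma)\lesssim1+M^{2\e}\int_{\R^{N-1}}\frac{e^{-|x'|/2}}{(|x'|+M^{-2})^{N-1}}\,dx'\lesssim M^{2\e}\log M .
$$
Hence $\|D_tu\|_\infty\lesssim M^{1-\e}$, which is integrable on $[0,T)$ by \eqref{time}. So $u$ is bounded, and Proposition \ref{key} is proved. $\square$

\section{Finite time blow up for the zero dispersion equation}

For $\alpha=0$, (EP) and its energy law read \cite{CL}
\begin{equation}\label{hyp}
\partial_tu+\dv\big(u\otimes u+\tfrac12|u|^2\mathrm{Id}\big)=0,\qquad\partial_t|u|^2+2\dv(|u|^2u)=0 .
\end{equation}
Let $B_R$ be the ball of radius $R$ about the origin, and let $\mathcal A=\{1<|x|<4\}$. We give $H^s(\mathcal A)$ the restriction norm.

\begin{thm}\label{zero}
Let $\alpha=0$, $N\ge1$ and $s>N/2+1$. There are $\delta,C>0$, depending only on $N$ and $s$, such that if $u_0\in H^s$ satisfies
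\begin{equation}\label{quiet}
\|R^{N/2}u_0(R\,\cdot)\|_{H^s(\mathcal A)}<\delta\,\|u_0\|_{L^2(B_R)}
\end{equation}
for some $R>0$, then $T\le CR^{1+N/2}/\|u_0\|_{L^2(B_R)}$. Consequently:
\begin{itemize}
\item[(i)] The data whose solutions blow up in finite time contain an open and dense subset of $H^s(\R^N)$.
\item[(ii)] If $s$ is an integer, $u_0\in H^s\setminus\{0\}$ and $|x|^i\nabla^iu_0\in L^2$ for $i\le s$, then $T<\infty$. In particular every nonzero Schwartz datum blows up.
\end{itemize}
\end{thm}

\noindent{\it Proof.} Replace $u$ by the solution $a\,u(aRt,Rx)$, where $a=R^{N/2}/\|u_0\|_{L^2(B_R)}$. We may then assume that $R=1$, $\|u_0\|_{L^2(B_1)}=1$ and $\|u_0\|_{H^s(\mathcal A)}<\delta$. Constants in this proof depend only on $N$ and $s$.

{\it Step 1.} Choose $v_0\in H^s(\R^N)$ with $v_0=u_0$ on $\mathcal A$ and $\|v_0\|_{H^s}\le\delta$. By Theorem \ref{lwp}, the solution $v$ exists on $[0,c_1/\delta]$ and satisfies $|v|\le C_1\delta$ there. Decrease $c_1$ so that $3C_1c_1\le1$.

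The system \eqref{hyp} has the form $\partial_tu+\sum_\mu S_\mu(u)\partial_\mu u=0$, where $S_\mu$ is linear in $u$ and
$$
\sum_\mu\eta_\mu S_\mu(u)=(u\cdot\eta)\mathrm{Id}+u\otimes\eta+\eta\otimes u .
$$
This matrix is symmetric and has operator norm at most $3|u||\eta|$. The difference $\phi=u-v$ solves
$$
\partial_t\phi+\sum_\mu S_\mu(v)\partial_\mu\phi=-\sum_\mu S_\mu(\phi)\partial_\mu u .
$$
Apply the $L^2$ energy inequality on the shrinking annulus $1+3C_1\delta t<|x|<4-3C_1\delta t$. The boundary terms have the favorable sign, and $\nabla u,\nabla v$ are bounded on compact time intervals. By Gronwall's lemma, $\phi=0$ there. Hence
$$
|u(t,x)|\le C_1\delta\qquad\text{for }2\le|x|\le3,\quad t<T_1:=\min\{T,c_1/\delta\}.
$$

{\it Step 2.} Take $\sigma\in C_0^\infty(B_3)$ with $0\le\sigma\le1$ and $\sigma=1$ on $B_2$. Set
$$
e(t)=\int\sigma|u|^2\,dx,\qquad\mathcal V(t)=\int\sigma\,x\cdot u\,dx .
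$$
By \eqref{hyp} and Step 1, for $t<T_1$,
$$
|e'|\le C\delta^3,\qquad\mathcal V'\ge\frac{N+2}2\,e-C\delta^2 .
$$
Since $1\le e(0)\le1+C\delta^2$, for small $\delta$ we get $1/2\le e\le2$ and $\mathcal V'\ge1/2$ on $[0,T_1)$. On the other hand $|\mathcal V|\le Ce^{1/2}$. So $T_1\le C_2$, with $C_2$ independent of $\delta$. Choosing $\delta<c_1/C_2$, we conclude that $T=T_1\le C_2$.

{\it Step 3.} For each $R$, condition \eqref{quiet} is open in $H^s$. Every nonzero element of $C_0^\infty$ satisfies it for large $R$. This proves (i). Under the hypotheses of (ii), the square of the left side of \eqref{quiet} is at most $C\sum_{i\le s}\int_{|x|>R}|x|^{2i}|\nabla^iu_0|^2dx$, which tends to $0$ as $R\to\infty$. The right side of \eqref{quiet} tends to $\delta\|u_0\|_{L^2}>0$. $\square$

\medskip
\noindent{\it Remark 5.1.} Some decay is necessary. The field $u=y^{-1}\omega(t,y)\,x$, with $y=|x|^{(N+2)/3}$, solves \eqref{hyp} when $\partial_t\omega+(N+2)\omega\,\partial_y\omega=0$. Let $\omega(0,y)$ be smooth and nondecreasing, equal to $y$ near $0$, and constant for large $y$. Then $u$ is a global smooth solution which decays like $|x|^{-(N-1)/3}$. We do not know whether, for $N\ge2$, every nonzero datum in $H^s$ blows up when $\alpha=0$.

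\section*{Appendix: proof of Lemma \ref{far}}

Write \eqref{P} as $\partial_tu+u\cdot\nabla u=\cB(u,u)$, with $\cB$ symmetric and bilinear. Since $s-2>N/2$, $\cB$ is bounded from $H^{s-1}\times H^{s-1}$ to $H^{s-1}$. Put $\bar u=v+w^z$ and $\phi=u-\bar u$. Then
$$
\partial_t\phi+u\cdot\nabla\phi=-\phi\cdot\nabla\bar u+\cB(\phi,u+\bar u)+f_z,
$$
where
$$
f_z=2\cB(v,w^z)-v\cdot\nabla w^z-w^z\cdot\nabla v .
$$
The term $f_z$ is bilinear in $(v,w)$, and bounded from $H^s\times H^s$ to $H^{s-1}$ uniformly in $z$. It vanishes when $v$ and $w^z$ have disjoint supports. The trajectories of $v$ and $w$ are compact in $H^s$, and $C_0^\infty$ is dense. Hence $\sup_{t\le t_1}\|f_z\|_{H^{s-1}}\to0$ as $|z|\to\infty$.

The standard commutator estimate gives
$$
\frac d{dt}\|\phi\|_{H^{s-1}}\le C\big(\|v\|_{H^s}+\|w\|_{H^s}+\|\phi\|_{H^{s-1}}\big)\|\phi\|_{H^{s-1}}+\|f_z\|_{H^{s-1}} .
$$
For small $\delta$ and large $|z|$, Gronwall's lemma and continuity give $\|\phi\|_{H^{s-1}}\le1$ as long as $u$ exists in $[0,t_1]$. Then $\nabla u$ stays bounded, and by Theorem \ref{lwp} the solution exists on all of $[0,t_1]$. $\square$

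\end{document}
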